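\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\cS{\mathcal{S}}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\fS{\mathfrak{S}}
\def\bN{\mathbf{N}}
\def\bm{\mathbf{m}}
\def\eps{\varepsilon}
\def\Vol{\mathrm{Vol}}
\def\Bad{\mathrm{Bad}}
\def\diam{\mathrm{diam}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title{Geodesic stars in the stable carpets and gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hausdorff dimension of the set of geodesic stars with $k$ arms in the $\alpha$-stable carpets and gaskets, the scaling limits of planar maps with large faces ($1<\alpha<2$). This dimension is $2\alpha+1-k$ for $k<2\alpha+1$, and the set is empty for $k>2\alpha+1$. In particular, no star has five arms, and stars with four arms exist for $\alpha>3/2$ but not for $\alpha<3/2$.
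\end{abstract}

\maketitle

\section{Introduction}

Geodesics in random planar geometries have a strong tendency to merge, and much work has gone into measuring the sets of points where they fail to do so. The basic objects here are the {\it $k$-stars}, i.e., the points from which one can draw $k$ non-trivial geodesics, called arms, no two of which have any other point in common. In the Brownian sphere, Le Gall's description \cite{LG10} of the geodesics towards a typical point shows that such a point is not a $2$-star. Stars then played a central role in Miermont's proof \cite{Mie13} of the convergence of quadrangulations, and were studied further in \cite{AKM}. Their dimension was obtained in two steps: Miller and Qian \cite{MQ} proved that it is at most $5-k$, and Le Gall \cite{LG22} proved the matching lower bound for $k\leq 4$. The corresponding question is also solved for the directed landscape, see \cite{Dau}. As recalled recently by Bhatia, Gwynne and Harper \cite{BGH}, it is open for the other models of random geometry. These authors prove that $3$-stars have dimension at least $2$ in a large class of spaces with trivial first homology.

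Planar maps leave the Brownian universality class when their face degrees have a heavy tail, of index $\alpha\in(1,2)$. Starting from the coding of maps by labelled mobiles \cite{BDG}, Le Gall and Miermont \cite{LGM} showed that such maps have subsequential scaling limits of dimension $2\alpha$. Curien, Miermont and Riera \cite{CMR} then proved that the limit is unique. It is a space with holes, called the {\it $\alpha$-stable carpet} for $\alpha\geq 3/2$ and the {\it $\alpha$-stable gasket} for $\alpha<3/2$. The paper \cite{CMR} also classifies the geodesics towards a typical point of this space. To our knowledge, neither the dimension of its $k$-stars for any $k\geq2$, nor any bound on their number of arms, was known.

In this paper, we show that the set $\fS_k$ of $k$-stars of the $\alpha$-stable carpet or gasket satisfies, almost surely,
\[
\dim \fS_k=2\alpha+1-k\quad\text{if }k<2\alpha+1\ ,\qquad\qquad \fS_k=\emptyset\quad\text{if }k>2\alpha+1
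\]
(Theorems \ref{th:upper} and \ref{th:lower}). {\it The maximal number of arms is thus $3$ for $\alpha<3/2$ and $4$ for $\alpha>3/2$}. In the only remaining case, $\alpha=3/2$ and $k=4$, we prove that the dimension is zero but do not decide whether the set is empty.

Our main tool is a decomposition of the space, below a fixed value of the distance labelling, into a Poisson family of {\it slices}. It plays the role of the slice decompositions of \cite{BG12,LG22} and of the special Markov property of the Brownian snake. The new difficulty is that labels cross a level along the boundary of a face, and that the slices attached to one face are not independent. They become so once each face receives a suitable random mark. For the upper bound we compare, as in \cite{MQ}, the arms of a star with geodesics towards a nearby typical point. No strong confluence theorem is needed for this: we only use the fact, discovered in \cite{CMR}, that typical geodesics bounce on faces. The lower bound follows the second moment scheme of \cite{LG22}.

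Here is the plan of the paper. Section 2 recalls the coding of the space by a labelled looptree and draws two consequences, on volumes (Sect.~2.3) and on almost geodesic paths (Sect.~2.4). Section 3 establishes the decomposition into slices and the resulting estimates at a single scale. These estimates are iterated in Section 4 to give the upper bound. Section 5 contains a two-point estimate and the lower bound. Section 6 discusses a few consequences and open questions.

\section{Coding by labelled looptrees}

\subsection{Definitions}
Fix $\alpha\in(1,2)$. Let $X$ be an excursion above the infimum of the spectrally positive stable process with Laplace exponent $q^\alpha$, under the It\^o measure whose local time is minus the infimum. Call $\sigma$ its duration. Each jump time $s$ carries an independent Brownian bridge $b_s$ from $0$ to $0$, whose duration is the size of the jump. For $s\leq t$, write $s\preceq t$ if $X_{s-}\leq \inf_{[s,t]}X$, and write $s\sim t$ (and $t\sim s$) if $s=t$ or $X_{s-}=X_t=\inf_{[s,t]}X$. The quotient by $\sim$ is the stable looptree of \cite{CK}. The \emph{label} of the time $t$ is the continuous version of
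\[
Z_t=a+\sum_{s\preceq t} b_s\big(\inf\nolimits_{[s,t]}X-X_{s-}\big)\ ,
\]
where $a$ is a real number. Equivalent times have the same label. We call these data a \emph{configuration} $\omega$, denote by $\bN_a$ their $\sigma$-finite law, and set $\bN=\bN_0$ and $Z_*=\min Z$.

We view $[0,\sigma]$ as a circle. The \emph{cost} of an arc $I$ with endpoints $s,t$ is $Z_s+Z_t-2\min_I Z$. A \emph{chain} is a finite sequence of arcs, the end of each being equivalent to the beginning of the next. Let $D(s,t)$ be the infimum of the total costs of the chains from $s$ to $t$. The quotient of the circle by $\{D=0\}$ is a metric space $(\cS,D)$. We write $\Pi$ for the projection, $\Vol$ for the image of Lebesgue measure, $B(x,r)$ for closed balls, $\rho=\Pi(0)$, and $\rho_*$ for the point of minimal label. Labels define a $1$-Lipschitz function $x\mapsto Z_x$ on $\cS$. The stable carpet or gasket is $\cS$ under $\bN(\cdot\mid\sigma=1)$. Our results are scale invariant, so it suffices to prove them under $\bN$.

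A \emph{loop} is a jump of $X$, say of size (or length) $\Delta$ at time $t$. Its \emph{block} is the time interval from $t$ to the return of $X$ to $X_{t-}$. Its \emph{point} of abscissa $u\in[0,\Delta]$ is the first time after $t$ at which $X=X_t-u$. The labels $f(u)$ of these points form its \emph{label path}, and the excursions of $X$ above its running infimum within the block are its \emph{decorations}. To \emph{decorate} a path $f$ means to attach to it a Poisson family of configurations with intensity $du\,\bN_{f(u)}$. The compensation formula and the strong Markov property give the following \emph{insertion rule}. Choosing $\omega$ under $\bN_a$ and one of its loops under the counting measure amounts to choosing $\omega$ under $\bN_a$ and a time $t$ under Lebesgue measure, and inserting at $t$ a decorated Brownian bridge from $Z_t$ to $Z_t$, with length chosen under the L\'evy measure $\mathrm{const.}\,\Delta^{-\alpha-1}d\Delta$.

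For $Z_*\leq y\leq Z_t$, the \emph{passage times} $\tau^+_t(y)$ and $\tau^-_t(y)$ are the first times with label $y$ met when going forwards, resp.\ backwards, around the circle from $t$. They have the same projection $\gamma_t(y)$, and $\gamma_t$ is the \emph{simple geodesic} from $t$. A path in $\cS$ is \emph{descending} if its length equals its initial label minus its final label. Such a path is a geodesic.

The letters $c,C$ denote positive constants which may change from line to line, and a \emph{dyadic} number is a power of $2$. All $\sigma$-fields are completed, so that events defined by the existence of certain paths are measurable.

\subsection{Known properties}
We use the following results of \cite{LGM,CMR}. Those about a single configuration hold $\bN_a$-almost everywhere.

\begin{itemize}
\item[(P1)] Multiplying labels by $r$, lengths of loops by $r^2$ and times by $r^{2\alpha}$ sends $\bN$ to $r^2\,\bN$. In particular $\bN(\sigma>v)=Cv^{-1/\alpha}$. The function $Z$ is H\"older of every order less than $1/(2\alpha)$, and $\max|Z|$ has moments of all orders under $\bN(\cdot\mid\sigma=1)$. The relation $\sim$ is closed, and the law of $(\sim,Z)$ is invariant under time reversal. The space $\cS$ is compact, geodesic and of dimension $2\alpha$.
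\item[(P2)] $\bN(Z_*<-r)=\bN(\max Z>r)=\kappa\, r^{-2}$, with $\kappa=\alpha(\alpha-1)/2$.
\item[(P3)] Under $\bN_a(d\omega)\mathbf 1_{t\leq\sigma}\,dt$, the labels of the times $s\preceq t$ are the successive values and left limits of a symmetric $(2\alpha-2)$-stable process started at $a$, stopped at a time chosen under Lebesgue measure. Each jump of this process corresponds to a loop whose block contains $t$, and leads from the origin of that loop to the point carrying the decoration which contains $t$.
\item[(P4)] $D(s,t)=0$ if and only if $s\sim t$ or $s$ and $t$ are joined by an arc of cost zero. A time at which $Z$ has a left or right local minimum is equivalent to no other time.
\item[(P5)] $D(x,\rho_*)=Z_x-Z_*$ for all $x$, and every geodesic towards $\rho_*$ is simple.
\item[(P6)] Given the measured metric space $(\cS,D,\Vol)$, the points $\rho$ and $\rho_*$ are independent with law $\Vol/\sigma$.
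\end{itemize}

By (P5), every descending path is an initial part of a simple geodesic. Moreover, for $Z_*\leq y<\min(Z_s,Z_t)$,
\begin{equation}\label{eq:merge}
\gamma_s(y)=\gamma_t(y)\iff Z\geq y\text{ on one of the two arcs joining $s$ and $t$}\ .
\end{equation}
Indeed, the right-hand side means that $\tau^+_s(y)$ and $\tau_t^+(y)$ are joined by an arc of cost zero. As these times are left local minima, (P4) gives the equivalence. The implication $\Leftarrow$ also holds for $y=\min(Z_s,Z_t)$.

It is convenient to shift the labels so that $Z_*$ is close to $0$. Set
\[
W_w=\{|Z_*|\leq w\}\ .
\]
By (P2), $\bN_a(W_w)\leq Cw$ for $a\geq2$ and $w\leq1$. If $F\geq0$ is unchanged by shifts of the labels, if $I$ is an interval of length at least $1$, and if $w\leq 1$, Fubini's theorem gives
\begin{equation}\label{eq:shift}
w\,\bN[F;\,D(\rho,\rho_*)\in I]\ \leq\ \int_I \bN_a[F;W_w]\,da\ \leq\ 2w\,\bN[F]\ .
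\end{equation}

\subsection{Volume estimates}
Bounds on the volume of balls appear in \cite{LGM,CMR}. The form we need has a short proof.

\begin{lem}\label{lem:vol}
For $r\leq 1$, $u\leq 1/2$ and any event $E$,
\begin{equation}\label{eq:vol}
\bN_a[\Vol\, B(\rho_*,r);E]\leq C r^{2\alpha}\log(1/u)\,\bN_a(E)+Cu^{10}\ .
\end{equation}
For all $h,H>0$,
\begin{equation}\label{eq:onesided}
\bN(Z_*\geq -h,\ \max Z\geq H)\leq CH^{-2}(h/H)^{\alpha+1}\ .
\end{equation}
\end{lem}
\begin{proof}
We first show that, for $v\geq r^{2\alpha}$,
\begin{equation}\label{eq:voltail}
\bN(\Vol\, B(\rho_*,r)\geq v)\leq Cr^{-2}\exp(-cv/r^{2\alpha})\ .
\end{equation}
Loops whose label path goes more than $2r$ below its origin appear at rate $cr^{-2\alpha}$ per unit time. Let $y=-jr$ with $j\geq0$ an integer. If $Z_*\in[y-r,y]$ and $\Vol\,B(\rho_*,r)\geq v$, then $Z$ spends a time at least $v$ below $y+r$, and no such loop appears during this time. Apply the Markov property when the time spent below $y+r$ reaches $v/2$. The measure of this event is then at most
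\[
\min\big(\bN(\sigma\geq v/2),\bN(Z_*\leq y+r)\big)\,e^{-cv/r^{2\alpha}}\leq C(1+j)^{-2}r^{-2}e^{-cv/r^{2\alpha}}\ .
\]
Summing over $j$ gives \eqref{eq:voltail}. Integrating \eqref{eq:voltail} over $v\geq Cr^{2\alpha}\log(1/u)$ gives \eqref{eq:vol}.

For \eqref{eq:onesided} we may assume $H=1$ by scaling, and $h\leq 1$ by (P2). The event implies $D(\rho,\rho_*)\leq h$ and $\diam\,\cS\geq1$. By (P6) and \eqref{eq:voltail} with $v=h^{\alpha+1}$, its measure is at most
\[
\bN\big[\sigma^{-1}\Vol\,B(\rho_*,h);\diam\,\cS\geq1\big]\leq h^{\alpha+1}\,\bN[\sigma^{-1};\diam\,\cS\geq1]+Ch^{-2}e^{-ch^{1-\alpha}}\ .
\]
By scaling, the last integral is a multiple of $\bN[(\diam\,\cS)^{2\alpha+2}\mid\sigma=1]$, which is finite since $\diam\,\cS\leq4\max|Z|$.
\end{proof}

\subsection{Almost descending paths}
Call a time $t$ \emph{exposed} if there are no sequences $s_n\sim t_n$ converging to $t$ strictly from opposite sides. We note that
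\begin{equation}\label{eq:exposed}
\text{a left local minimum $t$ of $Z$ with $X_t=\inf\nolimits_{[T,t]}X$ for some $T<t$ is exposed.}
\end{equation}
Indeed, if $T<s<t<s'$ and $s\sim s'$, then $X_{s-}\leq\inf_{[s,t]}X= X_t\leq X_{s-}$. Hence $s\sim t$, contrary to (P4). The next lemma is a version of the bouncing of geodesics on faces \cite{CMR}.

\begin{lem}\label{lem:exposed}
Almost everywhere, for every time $t$, the levels $y$ such that $\tau_t^+(y)$ is exposed are dense in $(Z_*,Z_t)$. The same holds for $\tau_t^-$.
\end{lem}
\begin{proof}
By scaling, the $\bN$-measure of the event that $\tau_0^+(y)$ is exposed for some $y<-r$ equals $\kappa' r^{-2}$, with $\kappa'\leq\kappa$. Let us show that $\kappa'>0$. Decorate a Brownian motion $f$ started at $0$. An excursion of $f$ above its running minimum at level $-y$, together with its decorations, goes down to some level $-y-x$. The pairs $(y,x)$ with $x>0$ form a Poisson measure, whose intensity is $\chi\,dy\,x^{-2}dx$ for some $\chi$, by scaling. For $y<1$, compute in two ways the probability that no decoration attached before the hitting time $S$ of $-y$ reaches $-1$:
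\[
(1-y)^\chi=\mathbf E\Big[\exp\Big(-\kappa\int_0^S(1+f(u))^{-2}du\Big)\Big]=(1-y)^{\alpha-1}\ .
\]
The second equality holds because $\psi(x)=x^{1-\alpha}$ solves $\frac12\psi''=\kappa x^{-2}\psi$. So $\chi=\alpha-1<1$. By \cite{FFS}, the set left uncovered by the intervals $(y,y+x)$ is the closed range of a stable subordinator of index $2-\alpha$. Discarding countably many endpoints, we find arbitrarily low levels which $f$ reaches before any decoration does.

Now consider under $\bN$ the first loop of length larger than $1$. Its length is unbounded and independent of the past, and the first half of its label path has a law equivalent to Wiener measure. So, with positive measure, a point of this loop other than its origin is a passage time $\tau_0^+(y)$. It is exposed by \eqref{eq:exposed}. Thus $\kappa'>0$.

By continuity and time reversal, it suffices to treat the forward passage times from a fixed rational time $q\geq0$ which occur before $\sigma$. Since $Z$ has countably many local minimum values, Lebesgue-almost every $y$ is almost surely not one of them. Fix such a $y$, and work on the event that $Z_q>y$ and $T=\tau_q^+(y)\in(q,\sigma)$. Then $Z$ takes values below $y$ immediately after the stopping time $T$. We must find exposed passage times arbitrarily close to $T$.

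The excursions of $X$ above its running infimum after $T$, with labels shifted to start from $0$, form a Poisson measure with intensity $du\,\bN$. Let $r(u)\geq0$ be the difference, when the excursion of index $u$ starts, between $Z$ and its running minimum since $T$. This process is predictable. Excursions which break the running minimum occur at rate $\kappa\,r(u)^{-2}$, and those which contain an exposed passage time from $q$ occur at rate $\kappa' r(u)^{-2}$. If $\int r(u)^{-2}du$ diverges at $0$, excursions of the second kind accumulate at $T$. If it converges, there is a right neighbourhood of $T$ with no excursion of the first kind. The passage times at levels slightly below $y$ then lie outside the excursions, and are exposed by \eqref{eq:exposed}.
\end{proof}

\begin{prop}\label{prop:stable}
Almost everywhere, for all levels $y_0<y_1<y_2<y_3$, there exists $\theta>0$ with the following property. Any path from label $y_3$ to label $y_0$, of length at most $y_3-y_0+\theta$, contains a point of label $\geq y_2$ and a point of label $\leq y_1$ which are joined by a descending path.
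\end{prop}
\begin{proof}
Otherwise, take counterexamples $P_n$ with $\theta\to0$. Along a subsequence and after parametrization by $[y_0,y_3]$, they converge uniformly to a descending path. This is the restriction of some $\gamma_t$, with $Z_t=y_3$. It suffices to show that, for any $y_0<y'<y''<y_3$, the set $P_n([y',y''])$ meets $\gamma_t$ for large $n$. Indeed, we then apply this once below $y_1$ and once above $y_2$.

By Lemma \ref{lem:exposed}, choose $y^\pm\in(y',y'')$ such that $\tau_t^-(y^-)$ and $\tau_t^+(y^+)$ are exposed. Let $J$ be the closed arc between these two times which contains $t$, and $J'$ the other closed arc. By (P4), a time which projects onto $\gamma_t(y)$, with $y\in[y',y'']$, is joined to $t$ by an arc on which $Z\geq y$. In particular it is a one-sided local minimum. This shows that $\gamma_t(y'')\notin\Pi(J')$, while $\gamma_t(y')\notin\Pi(J)$ because $Z>y'$ on $J$. By connectedness, for large $n$ the set $P_n([y',y''])$ contains a point $\Pi(s_n)=\Pi(s'_n)$ with $s_n\in J$ and $s_n'\in J'$. By (P4), there are two cases.

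Suppose that $s_n$ and $s_n'$ are joined by an arc of cost zero, possibly reduced to a point. This arc contains an endpoint of $J$. So $s_n$ is joined to $t$ by an arc on which $Z\geq Z_{s_n}$, and $\Pi(s_n)$ lies on $\gamma_t$ by \eqref{eq:merge}.

Suppose instead that $s_n\sim s'_n$ and $s_n\neq s_n'$, for infinitely many $n$. These times are not endpoints of $J$, by (P4). Take subsequential limits $s\sim s'$. They project into $\gamma_t([y',y''])$, so they are one-sided local minima, and $s=s'$. This time belongs to $J\cap J'$ and is not exposed, a contradiction.
\end{proof}

\section{Decomposition into slices}

\subsection{Definitions}
From now on, each loop of length $\Delta$ carries a \emph{mark} $\lambda=\Gamma/\Delta$, where the variables $\Gamma$ are independent and follow the Gamma law of parameter $\alpha+1/2$. The marks are part of the configuration.

We work under $\bN_a$ and fix a level $0<h<a$. A loop created at time $t$ is \emph{$h$-free} if $Z_s>h$ for all $s\preceq t$. An \emph{$h$-slice} is an excursion below $h$ of the label path of an $h$-free loop, together with its decorations. It occupies a closed interval of time whose endpoints have label $h$, and a time of this interval with label $\neq h$ is equivalent only to times of the interval. No loop inside an $h$-slice is $h$-free, so $h$-slices do not overlap.

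The \emph{depth} of an $h$-slice is $h$ minus its minimal label, and the slice is \emph{deep} if its depth is at least $h/2$. By continuity, finitely many slices have a depth larger than any given positive number. Let $\omega^h$ be the configuration obtained by cutting out the deep $h$-slices. The loops which carried them get shorter but keep their marks. Let $\cF_h$ be the $\sigma$-field generated by $\omega^h$, and let
\[
U_h=\{\Pi(t):\ Z_t>h\text{ and $t$ lies in no deep $h$-slice}\}\ .
\]

\begin{lem}\label{lem:local}
Almost everywhere, the following holds.

{\rm (i)} Every time of label $\leq h/2$ lies in a deep $h$-slice.

{\rm (ii)} If $x\in U_h$ and $D(x,x')<Z_x-h$, then $x'\in U_h$. For $x,x'\in U_h$, the quantity $\min(D(x,x'),Z_x-h)$ is determined by $\omega^h$. In particular, a path in $\{Z>h\}$ which meets $U_h$ stays in $U_h$, and its length is determined by $\omega^h$.

{\rm (iii)} The set $\{Z<h/2\}$, with its labels and the lengths of its paths, is determined by the ordered list of the deep $h$-slices.
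\end{lem}
\begin{proof}
(i) A symmetric stable process first passes below $h$ by a jump to a value $<h$, its previous infimum being $>h$. By (P3), Lebesgue-almost every time of label $<h$ therefore lies in an $h$-slice. A time of label $\leq h/2$ is thus in the closure of the union of the slices of depth $>h/4$, which is a finite union of closed intervals.

(ii) All labels on the arcs of a chain from $t$ of cost less than $Z_t-h$ are larger than $h$. If $t$ lies in no deep slice, such a chain cannot enter one, and it is a chain of $\omega^h$. Conversely, such a chain of $\omega^h$ avoids the places where slices were cut out, which have label $h$.

(iii) In a chain from $t$ of cost less than $h/2-Z_t$, the endpoints of all arcs have labels $<h/2$. By (i), these endpoints, and the times at which the minima on the arcs are attained, lie in deep slices. So the list determines these chains and their costs.
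\end{proof}

For $w\leq h/2$ and $H\geq 2h$, define the events
\begin{align*}
A_k(h,w)&=\{\text{at least $k$ of the $h$-slices contain a label $\leq w$}\}\ ,\\
T(h,H)&=\{\text{some deep $h$-slice contains a label $\geq H$}\}\ .
\end{align*}
Let $h'\leq h/2$. By Lemma \ref{lem:local}(i), every $h'$-slice is contained in a deep $h$-slice. This $h$-slice still contains the label $h'$ once the $h'$-slice is cut out. Hence $(\omega^{h'})^h=\omega^h$ and $\cF_h\subset\cF_{h'}$. For the same reason $A_k(h,w)\in\cF_{h'}$ if $h'\leq w$, and
\begin{equation}\label{eq:nest}
T(h,H)=\{\omega^{h'}\in T(h,H)\}\cup T(h',H)\ .
\end{equation}

\begin{lem}\label{lem:arms}
Let $k\geq2$ and $w\leq h/2$. If $k$ descending paths start in $U_h$ and reach the label $w$ at distinct points, then $A_k(h,w)$ holds.
\end{lem}
\begin{proof}
The paths follow simple geodesics from times $t_1,\dots,t_k$. These times lie in no deep slice, by the proof of Lemma \ref{lem:local}(ii). By \eqref{eq:merge}, each of the $k$ arcs which they delimit contains a label $<w$. It therefore contains an $h$-slice which reaches $w$.
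\end{proof}

\subsection{The Poisson property}
Let $n$ be the It\^o measure of Brownian excursions below $h$, normalized by $n(\text{height}>x)=1/(2x)$. Writing $\zeta$ for the duration, we have $n(1-e^{-\lambda\zeta})=\sqrt{\lambda/2}$. Let $\bm_\lambda$ be the measure on slices obtained by decorating an excursion chosen under $e^{-\lambda\zeta}\,n$. Finally, let $\ell(dp)$ be the sum of the local time measures at level $h$ of the label paths of the $h$-free loops, and let $\lambda(p)$ be the mark of the loop containing $p$. Cutting out an $h$-slice changes neither $\ell$, nor these marks, nor the other $h$-slices.

\begin{prop}\label{prop:poisson}
Given $\cF_h$, the deep $h$-slices $\xi$ and their positions $p$ form a Poisson measure with finite intensity $\Lambda=\mathbf 1_{\xi\text{ deep}}\,\ell(dp)\,\bm_{\lambda(p)}(d\xi)$.
\end{prop}
\begin{proof}
Apply the insertion rule. Whether the inserted loop is $h$-free does not depend on the inserted block. Its length and mark are distributed as
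\[
\mathrm{const.}\ \lambda^{\alpha-1/2}d\lambda\ e^{-\lambda\Delta}\,\frac{d\Delta}{\sqrt{2\pi\Delta}}\ .
\]
Let $\mathbf B_{y,y'}$ be the integral over $\Delta$ of the law of the Brownian bridge of duration $\Delta$ from $y$ to $y'$, weighted by the heat kernel. Given $\lambda$, the label path is thus distributed as $e^{-\lambda\Delta}\mathbf B_{y,y}$, with $y>h$ for a free loop. By excursion theory, marking an excursion below $h$ under $\mathbf B_{y,y}$ splits the path according to $\mathbf B_{y,h}\otimes n\otimes\mathbf B_{h,y}$. Marking a point under the local time at $h$ splits it according to $\mathbf B_{y,h}\otimes\mathbf B_{h,y}$. The weight $e^{-\lambda\Delta}$ is multiplicative under concatenation, and disjoint parts of the path have independent decorations. Using the insertion rule again, we obtain for $F\geq0$
\[
\bN_a\Big[\sum_{h\text{-slices }(p,\xi)}F(\omega-\xi,p,\xi)\Big]=\bN_a\Big[\iint F(\omega,p,\xi)\,\ell(dp)\,\bm_{\lambda(p)}(d\xi)\Big]\ ,
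\]
where $\omega-\xi$ is $\omega$ with $\xi$ cut out. Iterate this identity $j$ times, with a function which vanishes unless the $j$ slices are deep and the remaining configuration has no deep slice. On the event that there are exactly $j$ deep slices, we find that $\omega^h$ and the randomly ordered slices are distributed as
\[
\frac1{j!}\ \bN_a(d\omega;\text{ no deep $h$-slice})\ \Lambda^{\otimes j}\ .
\]
For $j=1$ this measure is finite by (P2), so $\Lambda$ is finite. The result follows.
\end{proof}

The depths of the slices are governed by $\nu_\lambda(x)=\bm_\lambda(\text{depth}\geq x)$.

\begin{lem}\label{lem:depth}
Uniformly in $\lambda\geq0$ and $x>0$,
\[
c\leq x\sqrt{1+\lambda x^2}\ \nu_\lambda(x)\leq C\ ,\qquad \nu_\lambda(x)\leq -x\,\nu_\lambda'(x)\leq C\nu_\lambda(x)\ .
\]
\end{lem}
\begin{proof}
By scaling, $\nu_\lambda(x)=g(\lambda x^2)/x$, where $g(\lambda)=\bm_0(e^{-\lambda\zeta};\text{depth}\geq1)$. By (P2), decorations reach depth $1$ at rate at least $\kappa$ along any excursion, and at rate at most $4\kappa$ along an excursion of height at most $1/2$. Hence
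\[
n\big(e^{-\lambda\zeta}(1-e^{-\kappa\zeta})\big)\leq g(\lambda)\leq n\big(e^{-\lambda\zeta}(1-e^{-4\kappa\zeta})\big)+n\big(e^{-\lambda\zeta};\text{height}>\tfrac12\big)\ .
\]
The last term is at most $e^{-\sqrt{\lambda/2}}$, and the other two are of order $(1+\lambda)^{-1/2}$. This proves the first claim. Since $g$ is smooth on $(0,\infty)$, convex and decreasing, $0\leq-\lambda g'(\lambda)\leq2g(\lambda/2)\leq Cg(\lambda)$, which proves the second.
\end{proof}

\subsection{Estimates at a single scale}
Set $\Phi(x)=\int\ell(dp)\,\nu_{\lambda(p)}(x)$ and $\varphi=\Phi(h/2)$, the total mass of $\Lambda$. By Lemma \ref{lem:depth}, $\Phi\leq-x\Phi'\leq C\Phi$. It follows that $\Phi(2h)\leq\varphi/4$ and $\Phi(3h/2)-\Phi(2h)\geq c\varphi$. The event $W_h$ holds as soon as the largest depth lies in $[h/2,2h]$, so that
\[
\bN_a(W_h\mid\cF_h)\geq e^{-\Phi(2h)}-e^{-\varphi}\geq e^{-\Phi(2h)}(1-e^{-3\varphi/4})\ .
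\]
For every $j\geq1$, we deduce
\begin{equation}\label{eq:relax}
\varphi^j e^{-\Phi(3h/2)}\leq C_j\ \bN_a(W_h\mid\cF_h)\ .
\end{equation}
The constant does not depend on $\omega^h$. This is what will allow us to iterate the following estimates without any information on the law of $\Phi$.

\begin{prop}\label{prop:onescale}
For $w\leq h/2$ and $H\geq2h$, with $C$ depending only on $\alpha$ and $k$,
\begin{align}
\bN_a(A_k(h,w)\cap W_w\mid\cF_h)&\leq C\,(w/h)^k\ \bN_a(W_h\mid\cF_h)\ ,\label{eq:A}\\
\bN_a(T(h,H)\cap W_{h/2}\mid\cF_h)&\leq C\,(h/H)^{\alpha+3}\ \bN_a(W_h\mid\cF_h)\ .\label{eq:T}
\end{align}
\end{prop}
\begin{proof}
On both events, no slice has depth larger than $3h/2$. This has conditional probability $e^{-\Phi(3h/2)}$, and is independent of the slices of smaller depth. The first event also requires $k$ slices with depths in $[h-w,h+w]$, a set of intensity at most $C(w/h)\varphi$. So \eqref{eq:A} follows from \eqref{eq:relax}.

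The second event requires a slice whose excursion has height at most $3h/2$, with a decoration which rises by at least $H/2$ and falls by at most $3h/2$. We have
\[
n(\zeta e^{-\lambda\zeta};\text{height}\leq 3h/2)\leq C\min(h,\lambda^{-1/2})\leq Ch^2\,\nu_\lambda(h/2)\ .
\]
By \eqref{eq:onesided}, such slices have intensity at most $C(h/H)^{\alpha+3}\varphi$. We conclude again by \eqref{eq:relax}.
\end{proof}

We also need a version of Proposition \ref{prop:stable} which is uniform in $\omega^h$. Fix a dyadic $L\geq256$ and $0<\theta<1/L$. A \emph{bad path at scale $h$} goes from label $h/8$ to label $2h/L$, has length at most $h/8-2h/L+\theta h$, and is such that no descending path joins one of its points of label $\geq h/16$ to one of its points of label $\leq 4h/L$. Its labels stay in $(h/L,h/4)$. Let $\Bad(h)$ be the event that such a path exists.

\begin{prop}\label{prop:bad}
For all $L$ and $\delta>0$, one can choose $\theta$ such that, for all $0<h<a$,
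\[
\bN_a(\Bad(h)\cap W_{h/4}\mid\cF_h)\leq\delta\ \bN_a(W_h\mid\cF_h)\ .
\]
\end{prop}
\begin{proof}
By scaling, take $h=1$. Let $Q_M$ be the event that some deep $\frac12$-slice is carried by a loop of mark larger than $M$. We use the same notation for the set of $1$-slices which contain such a $\frac12$-slice. We first show that
\begin{equation}\label{eq:marks}
\sup_\lambda\ \bm_\lambda(Q_M)/\nu_\lambda(1/2)\to0\quad\text{as }M\to\infty\ .
\end{equation}
By translation and scaling, $q_M=\sup_{3/4\leq y\leq1}\bN_y(Q_M)$ is at most $16$ times the $\bN_2$-measure of the event that some deep $1$-slice is carried by a loop of mark larger than $M/16$. So $q_M\to0$ by dominated convergence. Separating the excursions of height larger than $1/4$ from the others, we get
\[
\bm_\lambda(Q_M)\leq 2e^{-\sqrt{2\lambda}/4}+q_M(8\lambda)^{-1/2}\ .
\]
By Lemma \ref{lem:depth}, the ratio in \eqref{eq:marks} is thus uniformly small for $\lambda\geq\lambda_0$, if $\lambda_0$ and $M$ are large. For $\lambda\leq\lambda_0\leq M$, it is at most $\bm_0(Q_M)/\nu_{\lambda_0}(1/2)$, which tends to $0$ by dominated convergence. This proves \eqref{eq:marks}. Arguing as in Proposition \ref{prop:onescale}, we can fix $M$ such that
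\[
\bN_a(Q_M\cap W_{1/4}\mid\cF_1)\leq\tfrac\delta2\,\bN_a(W_1\mid\cF_1)\ .
\]

We now work at level $1/2$, to which $\Phi$, $\varphi$ and $\bm_\lambda$ refer in the rest of the proof. By Lemma \ref{lem:local}(iii), $\Bad(1)$ depends only on the ordered list of the deep $\frac12$-slices. Let $p_j(\theta)$ be its probability for a list of $j$ independent slices with law $\bm_0(\cdot\mid\text{deep})$. With positive $\bN_1$-measure there are exactly $j$ deep slices, and their law is then equivalent to that of such a list. Hence $p_j(\theta)\to0$ as $\theta\to0$, by Proposition \ref{prop:stable}. Moreover, $\bm_\lambda(\cdot\mid\text{deep})\leq C_M\,\bm_0(\cdot\mid\text{deep})$ for $\lambda\leq M$. Distinguishing according to the number of deep slices, we get for every $j_0$
\[
\bN_a(\Bad(1)\cap Q_M^c\cap W_{1/4}\mid\cF_{1/2})\leq\sum_{j=1}^{j_0}C_M^j\,p_j(\theta)\,\varphi^je^{-\varphi}+\frac{\varphi}{j_0}\,e^{-\Phi(3/4)}\ .
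\]
By \eqref{eq:relax}, this is at most $\frac\delta2\bN_a(W_{1/2}\mid\cF_{1/2})$ if we choose $j_0$ large and then $\theta$ small. It remains to condition on $\cF_1$ and to use $W_{1/2}\subset W_1$.
\end{proof}

\section{Upper bound on the dimension}

\subsection{Disjoint geodesics from a small ball}
Fix $2\leq k\leq 5$ and $\eta\in(0,1)$, on which constants may now depend. Let $R(w)$ be the event that there exist $k$ pairwise disjoint geodesics from $\{Z\leq w\}$ to $\{Z\geq1\}$. These geodesics are arbitrary, and need not point towards $\rho_*$.

\begin{prop}\label{prop:multi}
For $a\geq2$ and dyadic $w\leq1/2$, there is an event $G_w\in\cF_w$ such that $G'_w=G_w\cup T(w,1)$ satisfies
\[
R(w)\cap W_w\subset G'_w\qquad\text{and}\qquad \bN_a(G'_w\cap W_{w/2})\leq Cw^{k-\eta}\ .
\]
\end{prop}
\begin{proof}
Define
\[
E(h)=A_k(h/32,4h/L)\cup\{\text{some bad path at scale $h$ lies in $U_{h/L}$}\}\ .
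\]
This event belongs to $\cF_{h/L}$ by Lemma \ref{lem:local}(ii), since a descending path between two points of $U_{h/L}$ stays in $U_{h/L}$. Choose $\theta$ by Proposition \ref{prop:bad} with $\delta=L^{-k}$. Together with \eqref{eq:A} at level $h/32$, this gives, for every $G\in\cF_h$,
\begin{equation}\label{eq:step}
\bN_a(G\cap E(h)\cap W_{h/L})\leq C_0L^{-k}\,\bN_a(G\cap W_h)\ ,
\end{equation}
where $C_0$ does not depend on $L$. We fix $L$ so large that $C_0\leq L^\eta$.

For dyadic $u\in[w,1/2]$, set $h_j=uL^{-j}$, and let $m$ be the least $j\geq0$ with $\theta h_j<4w$. Then $w\leq h_m\leq 4w/\theta$. Let $K_u=\{\omega^u\in T(2u,1)\}$ if $u\leq1/4$, and let $K_{1/2}$ be the sure event. We define
\[
G_w=\bigcup_u\ K_u\cap E(h_0)\cap\dots\cap E(h_{m-1})\ \in\cF_w\ .
\]
By \eqref{eq:T}, $\bN_a(K_u\cap W_u)\leq Cu^5$. Since $W_{w/2}\subset W_{h_m}$, applying \eqref{eq:step} $m$ times, from the smallest scale to the largest, yields
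\[
\bN_a(G_w\cap W_{w/2})\leq C\sum_u (w/u)^{k-\eta}\,u^5\leq Cw^{k-\eta}\ .
\]
Also, $\bN_a(T(w,1)\cap W_{w/2})\leq Cw^5$ by \eqref{eq:T}. This proves the estimate.

It remains to prove the inclusion. Assume that $R(w)\cap W_w$ holds and that $T(w,1)$ fails. Let $u\leq1/2$ be the largest dyadic level at which $T(u,1)$ fails. By \eqref{eq:nest}, $K_u$ holds, and the upper ends of our $k$ geodesics lie in $U_{h'}$ for every dyadic $h'\leq u$. Let $h=h_j$ with $j<m$, so that $4w\leq\theta h$. We assume that $U_{h/L}$ contains no bad path at scale $h$, and must show that $A_k(h/32,4h/L)$ holds.

Let $P$ be one of the geodesics, parametrized by length from its lower end. Since $D(P(0),\rho_*)\leq2w$, we have $|Z_{P(t)}-Z_*-t|\leq2w$. Hence
\begin{equation}\label{eq:deficit}
t'-t\leq Z_{P(t')}-Z_{P(t)}+4w\qquad\text{for }t\leq t'\ .
\end{equation}
Follow $P$ from its upper end until it first reaches the label $2h/L$. This portion lies in $U_{h/L}$. By \eqref{eq:deficit}, its part after the first visit of the label $h/8$ satisfies the length condition for a bad path. As it is not bad, it contains points $x,x'$ with $Z_x\geq h/16$, $Z_{x'}\leq4h/L$ and $D(x,x')=Z_x-Z_{x'}$. Since $P$ is a geodesic, {\it $P$ itself is descending from $x$ to $x'$}. By \eqref{eq:deficit} again, the labels on $P$ between $x$ and the upper end are at least $h/16-4w>h/32$, so $x\in U_{h/32}$. We have found $k$ disjoint descending paths from $U_{h/32}$ to the label $4h/L$, and Lemma \ref{lem:arms} applies.
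\end{proof}

\subsection{Covering the set of stars}
Re-rooting turns this estimate into the first half of our result:

\begin{theo}\label{th:upper}
Almost surely, $\dim\fS_k\leq2\alpha+1-k$ if $k\leq2\alpha+1$, and $\fS_k$ is empty if $k>2\alpha+1$.
\end{theo}
\begin{proof}
We may assume $2\leq k\leq5$. By scaling and countable unions, it suffices to treat the set $\fS$ of $k$-stars with arms of length $4$. Let $\fS^w$ be its closed neighbourhood of radius $w/4$. If $\rho_*\in\fS^w$ and $W_{w/2}$ holds, removing from each arm an initial part of length $w/4$ shows that $R(w)$ holds. By Proposition \ref{prop:multi} and \eqref{eq:shift},
\[
\bN(\rho_*\in\fS^w,\ 2\leq D(\rho,\rho_*)\leq3)\leq Cw^{k-1-\eta}\ .
\]
The H\"older continuity of $Z$ implies that $\Vol\,B(x,r)\geq c(\omega)\,r^{2\alpha+\eta}$ for all $x$ and all $r\leq1$. In particular, the infimum $v_0$ of the volumes of the balls of radius $1/4$ is positive. For $x\in\fS^w$, the set of points at a distance between $2$ and $3$ from $x$ contains such a ball, centred on an arm. By (P6),
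\[
\bN[\sigma^{-2}\,v_0\,\Vol(\fS^w)]\leq Cw^{k-1-\eta}\ .
\]
Summing over dyadic $w$, we get $\Vol(\fS^w)=O(w^{k-1-2\eta})$ almost everywhere. So a family of disjoint balls of radius $w/4$ centred in $\fS$ has $O(w^{k-1-2\alpha-3\eta})$ elements. As $\eta$ is arbitrary, this bounds the dimension of $\fS$, and shows that $\fS$ is empty when $k-1-2\alpha>0$.
\end{proof}

\section{Lower bound on the dimension}

In this section $2\leq k<2\alpha+1$, so that $k\leq4$, and $\eps$ is a small dyadic number.

\subsection{Approximate stars}
Given $\omega$, let $v_1,\dots,v_k$ be the projections of independent uniform times. Let $\cE$ be the event that $D(\rho,v_i)\leq1$ for all $i$, that $\sigma\leq K$, and that $\cS$ is the union of at most $K$ sets of diameter at most $1/8$. The constant $K$ is fixed in Lemma \ref{lem:first} below. On $\cE$, let $\Sigma_\eps$ be the set of points $x$ with $5\leq D(\rho,x)\leq6$ for which there exist geodesics from $x$ to $v_1,\dots,v_k$, no two of which meet at a distance from $x$ lying in $(\eps,3)$. Outside $\cE$, let $\Sigma_\eps$ be empty. We set
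\[
\mu_\eps=\eps^{1-k}\,\mathbf 1_{\Sigma_\eps}\Vol\ .
\]
Directing the arms towards fixed typical points prevents them from collapsing in the limit:

\begin{lem}\label{lem:closed}
The sets $\Sigma_\eps$ are closed, and $\bigcap_\eps\Sigma_\eps\subset\fS_k$.
\end{lem}
\begin{proof}
Consider geodesics $\gamma_{t_n}$ from points $x_n\to x$ to $\rho_*$. Along a subsequence $t_n\to t$, and by \eqref{eq:merge} every point of $\gamma_t$ other than $x$ lies on $\gamma_{t_n}$ for large $n$. By (P6), geodesics towards each $v_i$ have the same property. Now let $x_n\in\Sigma_{\eps_n}$, with $x_n\to x$ and $\eps_n\to\eps\geq0$. If two of the limiting geodesics met at a distance from $x$ lying in $(\eps,3)$, the geodesics from $x_n$ would meet at the same point for large $n$, which is excluded. Both claims follow.
\end{proof}

\begin{lem}\label{lem:first}
If $K$ is large enough, then $\bN[\mu_\eps(\cS)]\geq c$.
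\end{lem}
\begin{proof}
By (P6), $\bN[\mu_\eps(\cS)]=\eps^{1-k}\,\bN[\sigma;\rho_*\in\Sigma_\eps]$. Call a configuration \emph{regular} if its duration and the $\frac14$-H\"older constant of its labels are at most a large constant $K_0$. Take a regular configuration $\omega_0$ with $\max|Z|\leq1/40$. At $k$ distinct points of its longest loop, add new decorations $\omega_1,\dots,\omega_k$, subject to two conditions:
\begin{itemize}
\item their minimal labels lie in $[-6,-5]$ and differ from each other by at most $\eps$;
\item each $\omega_i$ is regular once it is rescaled so that its minimum lies $1$ below its initial label.
\end{itemize}
The second condition is scale invariant. Under it, the minimal label of $\omega_i$ therefore has a density which is bounded below on $[-6,-5]$. So the admissible $k$-tuples have measure at least $c\,\eps^{k-1}$.

The loop and the $\omega_i$ can be recovered from the resulting configuration, as no other loop has the set $\{Z\leq-5\}$ contained in its block and spread over several of its decorations. By the insertion rule and Mecke's formula for the decorations, the construction thus produces a restriction of $\bN$.

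The resulting configuration has bounded duration and H\"older constant, so it satisfies the last two conditions of $\cE$ for a suitable $K$. The new decorations leave $k$ arcs on the time circle, whose lengths $l_1,\dots,l_k>0$ depend only on $\omega_0$ and the $k$ points. With probability at least $\prod(l_i/K)$, the time chosen for $v_i$ lies in the $i$th arc for every $i$. Then $v_i$ is joined to $\rho$ by a chain of at most $5$ arcs, each of cost at most $1/10$, so $\cE$ holds. By \eqref{eq:merge}, the simple geodesics from these $k$ times show that $\rho_*\in\Sigma_\eps$. Since $\sigma\geq l_1$, integrating over $\omega_0$ and the $k$ points gives the result.
\end{proof}

\subsection{The two-point estimate}
Let $r$ be dyadic, with $64\eps\leq r\leq2^{-7}$. For $x\in\cS$, consider the two properties
\begin{itemize}
\item[$\mathsf A(x)$:] there are $k$ geodesics of length $r$ from $x$, pairwise disjoint outside $B(x,\eps)$;
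\item[$\mathsf R(x)$:] there are $k$ pairwise disjoint geodesics from $B(x,24r)$ to $\cS\setminus B(x,2)$.
\end{itemize}
In the next lemma, it is essential that the loss $\eta$ affects the exponent of $r$ but not that of $\eps$.

\begin{lem}\label{lem:twoscale}
Let $V_*$ be the volume of $\{x:2r\leq D(x,\rho_*)\leq24r\}$. Then
\[
\bN\big[V_*;\ \mathsf A(\rho_*),\ \mathsf R(\rho_*),\ 4\leq D(\rho,\rho_*)\leq7\big]\leq C\,\eps^{k-1}\,r^{2\alpha-2\eta}\ .
\]
\end{lem}
\begin{proof}
We work under $\bN_a$ with $a\in[4,7]$, on the event that $W_\eps$, $\mathsf A(\rho_*)$ and $\mathsf R(\rho_*)$ hold. Set $w=32r$. Then $R(w)$ holds, hence so does $G_w'$. Also, $V_*$ is at most the time $V$ spent by $Z$ in $[r,25r]$.

Let $u$ be the largest dyadic level in $[8\eps,r/8]$ at which $T(u,r/2)$ fails, with $u=4\eps$ if there is none. Define $J_u=G'_w\cap T(2u,r/2)$ for $u<r/8$, and $J_{r/8}=G'_w$. We claim that each value of $u$ contributes to the integral of $V$ at most
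\begin{equation}\label{eq:contrib}
C(\eps/u)^k\ \bN_a[V;J_u\cap W_u]\ .
\end{equation}
This is clear for $u=4\eps$. For $u\geq8\eps$, no deep $u$-slice contains a label $\geq r/2$. So $V(\omega)=V(\omega^u)$, $\omega^u\in J_u$ by \eqref{eq:nest}, and $A_k(u,4\eps)$ holds by Lemma \ref{lem:arms}. We apply \eqref{eq:A} at level $u$. The claim follows, because $V(\omega^u)\leq V(\omega)$ always holds and $\omega^u\in J_u$ always implies $\omega\in J_u$.

For $u<r/8$, \eqref{eq:nest} shows that $J_u$ is contained in the union of $T(2u,1)$ and of $\{\omega^{2u}\in G'_w\}\cap T(2u,r/2)$. By \eqref{eq:T} at level $2u$ and Proposition \ref{prop:multi},
\[
\bN_a(J_u\cap W_u)\leq Cu^{\alpha+4}+C(u/r)^{\alpha+3}\,\bN_a(G'_w\cap W_{2u})\leq C(u/r)^{\alpha+3}\,r^{k-\eta}\ .
\]
The final bound also holds for $u=r/8$. On $W_u$ we have $V\leq\Vol\,B(\rho_*,26r)$. By \eqref{eq:vol}, the sum of the terms \eqref{eq:contrib} is therefore at most
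\[
C\eps^k\sum_{u\leq r/8}\Big((u/r)^{\alpha+3-k}\,r^{2\alpha-\eta}\log(1/u)+u^{10-k}\Big)\leq C\eps^k\,r^{2\alpha-2\eta}\ ,
\]
since $\alpha+3>k$. We conclude by \eqref{eq:shift}.
\end{proof}

\begin{prop}\label{prop:two}
For $0<\beta<2\alpha+1-k$ and $\eps\leq\delta\leq1/8$,
\[
\bN\big[\mu_\eps\otimes\mu_\eps\{(x,x'):D(x,x')\leq\delta\}\big]\leq C_\beta\,\delta^\beta\ .
\]
\end{prop}
\begin{proof}
We first bound the contribution $I_r$ of the pairs with $8r\leq D(x,x')\leq16r$, for $r$ as above. By symmetry we may assume $D(\rho,x)\leq D(\rho,x')$, at the price of a factor $2$. By (P6) we may replace the integral over $x'$ by the choice $x'=\rho_*$, at the price of a factor $\sigma\leq K$. We then use \eqref{eq:shift} to work under $\bN_a$, $a\in[5,6]$, on $W_\eps$.

In this setting $7r\leq Z_x\leq17r$. A path from $\rho$ to $x$ through $\{Z\leq r\}$ has length at least $(a-r)+6r>D(\rho,\rho_*)$, so it is not a geodesic. Hence $x\in U_r$ by Lemma \ref{lem:local}(ii). The volume of the admissible points $x$ is thus at most
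\[
Y=\Vol\{x\in U_r:\ 7r\leq Z_x\leq17r,\ \mathsf A(x)\}\ .
\]
This variable is $\cF_r$-measurable, since Lemma \ref{lem:local}(ii) determines all distances within $B(x,r)$. The points $v_i$ also lie in $U_r$, as $D(\rho,v_i)\leq1$. So $\rho_*\in\Sigma_\eps$ implies $A_k(r,4\eps)$, by Lemma \ref{lem:arms}. It also implies the event $G\in\cF_r$ that $U_r$ contains $k$ disjoint descending paths from label $5/2$ to label $2r$. By \eqref{eq:A},
\[
I_r\leq C\eps^{1-2k}\int_5^6\bN_a[Y;G\cap A_k(r,4\eps)\cap W_\eps]\,da\leq C\eps^{1-k}r^{-k}\int_5^6\bN_a[Y;G\cap W_r]\,da\ .
\]
On $G\cap W_r$, a point $x$ counted by $Y$ satisfies $6r\leq D(x,\rho_*)\leq18r$, and the $k$ descending paths end within distance $21r$ of $x$. Hence $Y$ is at most
\[
Y'=\Vol\{x:\ 2r\leq D(x,\rho_*)\leq24r,\ \mathsf A(x),\ \mathsf R(x),\ 4\leq D(\rho,x)\leq7\}\ .
\]
Exchanging $x$ and $\rho_*$ by (P6), we see that $\bN[Y']$ is the quantity bounded in Lemma \ref{lem:twoscale}. By \eqref{eq:shift},
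\[
I_r\leq C\eps^{1-k}r^{1-k}\,\bN[Y']\leq Cr^{2\alpha+1-k-2\eta}\ .
\]

Consider now the pairs with $D(x,x')\leq512\eps$. On $W_{2\eps}$, the condition $\rho_*\in\Sigma_\eps$ implies $R(4\eps)$. So $\bN(\rho_*\in\Sigma_\eps)\leq C\eps^{k-1-\eta}$ by Proposition \ref{prop:multi} and \eqref{eq:shift}. By \eqref{eq:vol}, these pairs contribute at most
\[
K\eps^{2-2k}\,\bN[\Vol\,B(\rho_*,512\eps);\rho_*\in\Sigma_\eps]\leq C\eps^{2\alpha+1-k-2\eta}\ .
\]
It remains to sum over $r$, with $\eta$ small enough.
\end{proof}

\subsection{The dimension of the set of stars}
The two moment estimates give the second half of our result:

\begin{theo}\label{th:lower}
Almost surely, for every $k<2\alpha+1$ and every non-empty open set $O\subset\cS$, we have $\dim(\fS_k\cap O)=2\alpha+1-k$.
\end{theo}
\begin{proof}
Fix $0<\beta<\beta'<2\alpha+1-k$. We first show that $\dim\fS_k\geq\beta'$ with positive measure. For $k=1$ this is part of (P1), so let $k\geq2$. The covering condition in $\cE$, the Cauchy--Schwarz inequality and Proposition \ref{prop:two} give $\bN[\mu_\eps(\cS)^2]\leq C$. Using Proposition \ref{prop:two} with an exponent larger than $\beta'$, we then get
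\[
\bN\Big[\iint\max(D(x,x'),\eps)^{-\beta'}\mu_\eps(dx)\,\mu_\eps(dx')\Big]\leq C\ .
\]
All the $\mu_\eps$ vanish outside the event $\{\diam\,\cS\geq5\}$, which has finite measure. By Lemma \ref{lem:first} and the Paley--Zygmund and Markov inequalities, there is for each $\eps$ an event of measure at least $c$ on which $c\leq\mu_\eps(\cS)\leq C$ and the double integral is at most $C$. With positive measure, infinitely many of these events occur. A weak limit of the corresponding $\mu_\eps$ is then a non-zero measure with finite $\beta'$-energy. It is carried by $\fS_k$, by Lemma \ref{lem:closed}. So $\dim\fS_k\geq\beta'$ by Frostman's criterion.

On this event there is a ball $B(x,4\delta)$ outside which $\fS_k$ has dimension larger than $\beta$. By (P6), $\rho$ and $\rho_*$ both lie in $B(x,\delta)$ with positive conditional probability, and then $\gamma_0\subset B(x,4\delta)$. So the event
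\[
\mathcal G=\{\dim(\fS_k\setminus\gamma_0)>\beta\}
\]
has positive measure. It is scale invariant, hence $\bN(\mathcal G)=\infty$ by (P1). Consequently, every loop has a decoration belonging to $\mathcal G$. Every non-empty open set contains the projection of the block of some loop, hence of such a decoration.

Let $\omega'$ be a decoration, occupying the interval $[t_1,t_2]$. Let $(\cS',D')$ be the space which it codes, and $\gamma'_0$ the simple geodesic from its initial time. Consider an arc, in the circle of either $\omega$ or $\omega'$, which starts at $s\in(t_1,t_2)$ and contains $t_1$ or $t_2$. If $y$ is the minimal label between $s$ and that time, the arc has cost at least $Z_s-y$, and $Z_s-y\geq D'(s,\gamma_0')$ by \eqref{eq:merge}. By induction on the number of arcs, a chain from $s$ of cost less than $D'(s,\gamma_0')$ stays in $(t_1,t_2)$, in either configuration. So $\cS'\setminus\gamma'_0$ maps into $\cS$ by a local isometry. Such a map sends $k$-stars to $k$-stars and preserves Hausdorff dimension. Hence $\dim(\fS_k\cap O)>\beta$ for every $O$, almost everywhere. Letting $\beta$ increase to $2\alpha+1-k$ and using Theorem \ref{th:upper} ends the proof.
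\end{proof}

\section{Conclusion}

We have shown that, in the stable carpets and gaskets, each additional arm of a star costs one unit of dimension, whatever the value of $\alpha$. The reason is visible in \eqref{eq:A}: $k$ arms require a near tie between the depths of $k$ slices, and these depths form a Poisson process with a regular intensity. Setting formally $\alpha=2$ gives the values $5-k$ of \cite{MQ,LG22}, while $\alpha=1$ gives the values $3-k$ of the Brownian tree. Note that $3$-stars have dimension $2\alpha-2<2$, in contrast with the lower bound of \cite{BGH} for spaces without holes. Note also that the threshold $\alpha=3/2$ for the existence of $4$-stars is the one below which faces touch each other \cite{CMR}.

The existence of $4$-stars at $\alpha=3/2$ is not decided here, because of the loss $\eta$ in Proposition \ref{prop:multi}. It is the analogue of the question on $5$-stars in the Brownian sphere raised in \cite{LG22}. Another natural problem is to classify the networks formed by all the geodesics between two points, in the spirit of \cite{AKM,MQ,Dau}. Theorem \ref{th:upper} already implies that two points are never joined by five internally disjoint geodesics, nor by four in the gasket.

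\end{document}
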